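\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tu}{\tilde u}
\newcommand{\thin}{\{y_n=0\}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\di}{div}

\begin{document}

\title[Sharp rates for the parabolic Signorini problem]{Sharp convergence rates at singular points of the parabolic Signorini problem}
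\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal rate at which a solution of the parabolic Signorini problem approaches its blow-up at a point of vanishing order $2m$. The rescaled Gaussian distance to the blow-up is $O(1/\ln|\ln|t||)$, and the difference of the squared norms is bounded by the cube of this quantity. Both rates are attained for every dimension $n\ge2$ and every $m\ge1$, which settles a problem posed by W.~Shi. We also characterize the blow-ups that can be approached more slowly than any power, and for $m=1$ we determine the slow rate for each of them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about the speed of convergence to blow-ups in the parabolic Signorini problem
\begin{equation}\label{eq:P}
\begin{split}
\p_tu-\Delta u=f&\quad\text{in }\R^n_+\times(-1,0),\\
u\ge0,\quad \p_nu\le0,\quad u\,\p_nu=0&\quad\text{on }\{x_n=0\}\times(-1,0).
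\end{split}
\end{equation}
Here $n\ge2$, $x=(x',x_n)$ and $\R^n_+=\{x_n>0\}$. For $t<0$ let $G(x,t)=(4\pi|t|)^{-n/2}e^{|x|^2/(4t)}$. All solutions are assumed to have the following qualitative regularity.
\begin{itemize}
\item[(A)] $D^2u$ and $\p_tu$ belong to $L^2_{loc}(\overline{\R^n_+}\times[-1,0))$, and for every $t_0\in(-1,0)$
\[
\int_{-1}^{t_0}\int_{\R^n_+}\big(u^2+|\nabla u|^2+|2t\p_tu+x\cdot\nabla u|^2\big)G\,dx\,dt<\infty .
\]
\end{itemize}
This follows from the standing assumptions of \cite{Shi}. It also holds for local solutions multiplied by a cut-off function, see \cite{AU,DGPT}.

\subsection{Main results}
Fix an integer $m\ge1$. Let $\E_{2m}$ be the space of caloric polynomials that are even in $x_n$ and parabolically $2m$-homogeneous. Let $\E^+_{2m}$ be the cone of those that are nonnegative on $\{x_n=0,\ t\le0\}$. Its nonzero elements are the blow-ups at the singular free boundary points of frequency $2m$ \cite{DGPT}. The vanishing order of $u$ at the origin is measured by
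\[
H_u(r):=\frac1{r^2}\int_{-r^2}^0\int_{\R^n_+}u^2G\,dx\,dt .
\]
Given $p\in\E_{2m}^+$, we consider the distance to $p$, the excess of the squared norm, and the Weiss energy, all as functions of $\tau=-\ln|t|$:
\begin{gather*}
\cD(\tau):=\Big(\frac1{|t|^{2m}}\int_{\R^n_+}|u-p|^2G\,dx\Big)^{1/2},\qquad
\cN(\tau):=\frac1{|t|^{2m}}\int_{\R^n_+}(u^2-p^2)G\,dx,\\
\cW(\tau):=\frac1{|t|^{2m}}\int_{\R^n_+}\big(|t||\nabla u|^2-mu^2\big)G\,dx .
\end{gather*}
We say that $u$ has \emph{blow-up} $p$ if $\cD(\tau)\to0$ as $\tau\to\infty$. Our first result gives rates that are uniform over all blow-ups.

\begin{thm}\label{thm:upper}
There are $\gamma,C>0$, depending only on $n$ and $m$, with the following property. Let $u$ solve \eqref{eq:P} with $f=0$. Suppose that $\int_{\R^n_+}u(x,-1)^2G(x,-1)\,dx\le1$ and that $H_u(r)=O(r^{4m-\gamma})$ as $r\to0$. Then $u$ has a blow-up $p\in\E^+_{2m}$, and for all $\tau\ge2$
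\begin{equation}\label{eq:rates}
\cD(\tau)\le\frac{C}{\ln\tau},\qquad 0\le\cN(\tau)\le\frac{C}{(\ln\tau)^3},\qquad 0\le\cW(\tau)\le\frac{C}{\tau(\ln\tau)^4}.
\end{equation}
Moreover, either $p\ne0$ or $H_u(r)=O(r^{4m+\gamma})$.
\end{thm}

Shi \cite[Theorem 1.2 and its proof]{Shi} obtained $\cN\le C/\ln\tau$, $\cW\le C/(\tau(\ln\tau)^2)$ and $\cD\to0$, for solutions that start close to $\E_{2m}^+$. Improving these rates and deciding their optimality is posed there as an open problem. The next two theorems show that \eqref{eq:rates} is optimal. They also describe how the rate depends on $p$.

We call a solution with blow-up $p$ \emph{fast} if $\cD=O(|t|^{\gamma})$, and \emph{slow} if $|t|^{-\eps}\cD\to\infty$ as $t\to0$ for every $\eps>0$. Here $\gamma=\gamma(n,m)>0$ is again a sufficiently small constant.

\begin{thm}\label{thm:slow}
Let $f=0$ and $p\in\E^+_{2m}\setminus\{0\}$.
\begin{itemize}
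\item[(i)] Every solution with blow-up $p$ is either fast or slow.
\item[(ii)] A slow solution with blow-up $p$ exists if and only if $p(x',0,t)=0$ for some $(x',t)\ne(0,0)$ with $t\le0$.
\end{itemize}
\end{thm}

Put $\vartheta_1(\tau):=e^{-\sqrt\tau}$, and $\vartheta_k(\tau):=\tau^{-2/(k-1)}$ for $k\ge2$.

\begin{thm}\label{thm:exact}
Let $u$ solve \eqref{eq:P} with $f=0$ and have blow-up $p\in\E^+_{2m}\setminus\{0\}$. The following estimates hold for all large $\tau$, with $c,C>0$ depending on $u$.
\begin{itemize}
\item[(i)] Suppose that $p(x',0,t)\ge a|t|(|x'|^2+|t|)^{m-1}$ for $t\le0$ and some $a>0$. If $u$ is slow, then
\[
\cD(\tau)\ge\frac{c}{\ln\tau},\qquad \cN(\tau)\ge\frac{c}{(\ln\tau)^3},\qquad \limsup_{\tau\to\infty}\,\tau(\ln\tau)^4\,\cW(\tau)>0 .
\]
\item[(ii)] Suppose that $p(x',0,0)>0$ for $x'\ne0$. Then $\cD(\tau)\le\vartheta_{n-1}(c\tau)$. If in addition $u$ is slow and $x'\mapsto p(x',0,-1)$ has an invertible Hessian at each of its zeros, then $\cD(\tau)\ge\vartheta_{n-1}(C\tau)$.
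\item[(iii)] Suppose that $m=1$ and $p(x',0,t)=x'\cdot Ax'$, with $A$ symmetric of rank $k$. If $u$ is slow, then $\vartheta_k(C\tau)\le\cD(\tau)\le\vartheta_k(c\tau)$.
\end{itemize}
\end{thm}

For all $n\ge2$ and $m\ge1$ there is a $p\in\E_{2m}^+$ with $p(x',0,t)=-t(|x'|^2-t)^{m-1}$, see \eqref{eq:CK}. It vanishes on $\{x_n=0,\ t=0\}$. By Theorems \ref{thm:slow}(ii) and \ref{thm:exact}(i), \emph{none of the three rates in \eqref{eq:rates} can be improved}. In particular, the decay by a power of $\tau$ known for the elliptic problem is false for the parabolic one. Theorem \ref{thm:exact}(ii) recovers it when $p(x',0,0)>0$ for $x'\neq0$.

For $m=1$ the theorems cover every blow-up. Write $p(x',0,t)=a|t|+x'\cdot Ax'$, where $a\ge0$ and $A\ge0$ has rank $k$. Then the possibilities are as follows.
\begin{center}
\begin{tabular}{l|l}
blow-up & $\cD(\tau)$ for slow solutions\\ \hline
$a>0$, $k=n-1$ & there are no slow solutions\\
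$a>0$, $k<n-1$ & comparable to $1/\ln\tau$\\
$a=0$, $k\ge2$ & comparable to $\tau^{-2/(k-1)}$\\
$a=0$, $k=1$ & between $e^{-C\sqrt\tau}$ and $e^{-c\sqrt\tau}$
\end{tabular}
\end{center}
For $m\ge2$ there are more degenerate blow-ups, whose individual rates we do not determine. Theorem \ref{thm:upper} extends to $f\ne0$, and hence to local solutions. This gives an explicit modulus of continuity for the blow-ups along the singular set, see Section \ref{sec:pert}.

\subsection{Main ideas of the proof}
We use the framework of \cite{Shi}. In the variables $y=x/(2\sqrt{|t|})$ and $\tau$, the problem is a constrained gradient flow of the Weiss energy. One writes the solution as $P+v$, where $P$ is its projection to $\E_{2m}$. The following heuristic explains the rate. If $m=1$ and $P=1-\eps|y'|^2$ on $\thin$, contact occurs only where $|y'|^2\gtrsim1/\eps$. The Gaussian weight there is about $e^{-1/\eps}$, which suggests $\dot\eps\approx-e^{-1/\eps}$ and $\eps\approx1/\ln\tau$.

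The upper bounds come from the epiperimetric inequality $\cW'\le-c\,\cW^2|\ln\cW|^4$ for small $\cW>0$. The exponent of the logarithm in \cite{Shi} is $2$, which just fails to bound the length of the trajectory. We gain the two extra powers by testing the equation with $|y|^{-2}(y\cdot\nabla v-2mv)$ for large $|y|$. The Gaussian weight makes the resulting bulk term coercive. On the contact set, the test function equals $-\frac12|y|^{-2}\Delta P$, and so grows like $|y|^{2m-4}$ instead of $|y|^{2m}$.

For the lower bounds we derive a differential inequality for a combination of $\cW$ and one moment of the solution. Its error term is a weighted capacity of the set where $p$ is small. Slow solutions with a prescribed blow-up are then found by a degree argument.

\subsection{Known results}
Uniqueness and continuity of the blow-ups at singular points were proved, without a rate, by Danielli, Garofalo, Petrosyan and To \cite{DGPT}. They used a Monneau type formula, following the elliptic work \cite{GP}. To our knowledge, the estimates of \cite{Shi} quoted above are the best general rates previously available.\footnote{In \cite[Theorem 1.2]{Shi} the bound is displayed with $|u^2-p^2|$ under the integral, while the proof estimates $\cN$. The version with the absolute value inside follows from our bound for $\cD$ by the Cauchy--Schwarz inequality.} Recently, Carducci, Colombo and Torres-Latorre \cite{CCT} obtained power rates at odd frequencies. They also showed that, at quadratic points of solutions increasing in time, the blow-up is independent of $t$ and the second blow-up has frequency $2$. Convergence slower than any power in the situation of Theorem \ref{thm:exact}(iii) is therefore already present in their work.

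For the elliptic problem, logarithmic rates are due to Colombo, Spolaor and Velichkov \cite{CSV1} and were improved by Savin and Yu \cite{SY}. The upper bound in Theorem \ref{thm:exact}(ii) is a parabolic counterpart of \cite{SY}. It uses their observation that a negative minimum of depth $d$ persists on a ball of radius $c\sqrt d$. \L ojasiewicz inequalities for constrained flows were introduced in \cite{CSV2}, and Proposition \ref{prop:loj} is an inequality of this kind. From \cite{CSV1,Shi} we take the use of a positive eigenfunction and the estimate of the negative part of $P$. The splitting at a radius of order $\sqrt{|\ln\cW|}$ is from \cite{Shi}.

Slow convergence is known in related problems. Figalli and Serra \cite{FS} found it in the classical obstacle problem. An iterated logarithm appears in the work of Herrero and Vel\'azquez \cite{HV} on the one-dimensional supercooled Stefan problem; see \cite{EKM} for slow convergence in higher dimensions. Corrections resembling $\vartheta_k$ occur in extinction rates for the Stefan problem, see \cite{FRT} and the references there. Removing unstable modes by a topological argument is a standard device in such constructions.

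\medskip
Section \ref{sec:conf} sets up the flow and Section \ref{sec:epi} proves the epiperimetric inequality. Theorems \ref{thm:upper} and \ref{thm:slow}(i) are derived in Section \ref{sec:cons}, and Theorems \ref{thm:slow}(ii) and \ref{thm:exact} in Section \ref{sec:opt}. Section \ref{sec:pert} treats $f\neq0$. The appendix contains two capacity estimates. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $m$.

\section{Self-similar coordinates and the Weiss energy}\label{sec:conf}

Let $d\mu=\pi^{-n/2}e^{-|y|^2}dy$ on $\R^n_+$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2_\mu$, and $\|w\|_1^2=\|w\|^2+\|\nabla w\|^2$ for $w\in W^{1,2}_\mu$. Balls in $\thin$ are denoted by $B'_r$. Integrating $\di(yw^2e^{-|y|^2})$ gives
\begin{equation}\label{eq:hardy}
\big\||y|w\big\|\le C\|w\|_1 .
\end{equation}
Define
\[
\cL:=\tfrac14\Delta-\tfrac y2\cdot\nabla+m,\qquad W(w,\phi):=\tfrac14\la\nabla w,\nabla\phi\ra-m\la w,\phi\ra,\qquad W(w):=W(w,w),
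\]
and $\cK:=\{w\in W^{1,2}_\mu: w\ge0\text{ on }\thin\}$. If $u$ solves \eqref{eq:P}, then
\[
\tu(y,\tau):=e^{m\tau}u(2e^{-\tau/2}y,-e^{-\tau}),\qquad\tau\ge0,
\]
satisfies the Signorini conditions on $\thin$, and
\begin{equation}\label{eq:flow}
\p_\tau\tu=\cL\tu+F,\qquad F(y,\tau):=e^{(m-1)\tau}f(2e^{-\tau/2}y,-e^{-\tau}).
\end{equation}
We identify $p\in\E_{2m}$ with the function $y\mapsto p(2y,-1)$. Then
\[
\cD(\tau)=\|\tu(\tau)-p\|,\qquad\cN(\tau)=\|\tu(\tau)\|^2-\|p\|^2,\qquad\cW(\tau)=W(\tu(\tau)).
\]

For $j\ge0$ let $\E_j$ be the span of the Hermite polynomials of degree $j$ that are even in $y_n$. For $j=2m$ this agrees with the identification above. These spaces form an orthogonal decomposition of $L^2_\mu$. If $\Pi_j$ denotes the projection to $\E_j$, then
\begin{equation}\label{eq:spec}
W(w,\phi)=\sum_j\big(\tfrac j2-m\big)\la\Pi_jw,\Pi_j\phi\ra,\qquad\|w\|_1^2=\sum_j(1+2j)\|\Pi_jw\|^2 .
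\end{equation}
We put $\E_<:=\bigoplus_{j<2m}\E_j$ and $\Pi_<:=\sum_{j<2m}\Pi_j$.

Every parabolically $2m$-homogeneous polynomial $Q(x',t)$ is the trace of exactly one element of $\E_{2m}$, namely
\begin{equation}\label{eq:CK}
\sum_{j=0}^m\frac{x_n^{2j}}{(2j)!}(\p_t-\Delta_{x'})^jQ .
\end{equation}
Hence there is $h\in\E_{2m}$ with $\|h\|=1$ and $h(y',0)=c_h(1+|y'|^2)^m$, $c_h>0$. For every polynomial $q$ of degree at most $2m$,
\begin{equation}\label{eq:dom}
|q|\le C\|q\|\,h\quad\text{on }\thin .
\end{equation}
So $p\in\E^+_{2m}$ is an interior point of $\E^+_{2m}$ if and only if $\inf_{\thin}p/h>0$. By homogeneity, the condition in Theorem \ref{thm:slow}(ii) says exactly that $p\in\p\E^+_{2m}$.

We call a pair $(w,g)\in\cK\times L^2_\mu$ \emph{admissible} if
\[
W(w,\phi-w)+\la g,\phi-w\ra\ge0\quad\text{for all }\phi\in\cK .
\]
The classical $W^{2,2}$ estimate for the elliptic Signorini problem \cite{Br72} gives $\|w\|_{W^{2,2}(B_R^+)}\le C_R(\|w\|_1+\|g\|)$ for every $R$. Thus $\cL w=g$, and the Signorini conditions hold almost everywhere. The measure
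\[
d\nu:=-\tfrac14\pi^{-n/2}\p_nw(y',0)\,e^{-|y'|^2}dy'
\]
is nonnegative and concentrated on $\{w(\cdot,0)=0\}$. Since $w(\cdot,0)\in W^{1,2}_{loc}(\R^{n-1})$, we have
\begin{equation}\label{eq:contact}
w=0\quad\text{and}\quad y\cdot\nabla w=0\qquad\nu\text{-a.e.}
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:weak}
W(w,\phi)+\la g,\phi\ra=\int\phi\,d\nu\qquad\text{for all }\phi\in W^{1,2}_\mu .
\end{equation}
(If $\phi$ does not have compact support, cut off $\phi_+$ and $\phi_-$ and use monotone convergence.) Conversely, if $w\in W^{1,2}_\mu\cap W^{2,2}_{loc}$ satisfies the Signorini conditions and $\cL w\in L^2_\mu$, then \eqref{eq:weak} shows that $(w,\cL w)$ is admissible.

We always decompose
\[
w=P+v,\qquad P:=\Pi_{2m}w,\qquad\text{and write}\qquad\delta:=\|g\| .
\]
By \eqref{eq:spec}, $W(w,\cdot)=W(v,\cdot)$ and $W(w)=W(v)$.

\begin{lemma}\label{lem:basic}
For every admissible pair,
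\[
\int h\,d\nu\le\delta,\qquad c\|v\|_1^2-C\delta^2\le W(w)\le\min\{\|v\|_1^2,\ \delta\|w\|\}.
\]
\end{lemma}
\begin{proof}
The choices $\phi=h$ and $\phi=w$ in \eqref{eq:weak} give $\int h\,d\nu=\la g,h\ra\le\delta$ and $W(w)=-\la g,w\ra\le\delta\|w\|$. For $j<2m$, take $\phi=\Pi_jw$ and use \eqref{eq:dom}. This gives $\frac12\|\Pi_jw\|^2\le C\delta\|\Pi_jw\|$, so $\|\Pi_<w\|\le C\delta$. The remaining bounds follow from \eqref{eq:spec}.
\end{proof}

A \emph{trajectory} is a function $\tu\in W^{1,2}_{loc}([0,\infty);L^2_\mu)$ such that $(\tu(\tau),\p_\tau\tu(\tau))$ is admissible for a.e.\ $\tau$. By the discussion above, trajectories correspond exactly to the solutions of \eqref{eq:P} with $f=0$ that satisfy (A). Along a trajectory, $P$, $v$, $\delta$ and $\nu$ depend on $\tau$.

\begin{lemma}\label{lem:flow}
\begin{itemize}
\item[(i)] A trajectory takes values in $\cK$, and $\cW$ is locally absolutely continuous on $[0,\infty)$. For a.e.\ $\tau$,
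\begin{equation}\label{eq:ident}
\cW'=-2\delta^2,\qquad(\|\tu\|^2)'=-2\cW,\qquad\la\tu,q\ra'=\int q\,d\nu\quad(q\in\E_{2m}).
\end{equation}
\item[(ii)] Every element of $\cK$ is the initial value of a unique trajectory. Any two trajectories satisfy $\|\tu_1(\tau)-\tu_2(\tau)\|\le e^{m\tau}\|\tu_1(0)-\tu_2(0)\|$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\varphi(w)=\frac18\|\nabla w\|^2$ on $\cK$ and $\varphi=+\infty$ elsewhere in $L^2_\mu$. This functional is convex and lower semicontinuous. A pair $(w,g)$ is admissible if and only if $mw-g\in\p\varphi(w)$.

We use the following chain rule \cite[Lemme 3.3]{Br73}. If $w\in W^{1,2}(0,T;L^2_\mu)$, $\xi\in L^2(0,T;L^2_\mu)$ and $\xi\in\p\varphi(w)$ a.e., then $\varphi(w)$ is absolutely continuous on $[0,T]$ with derivative $\la\xi,w'\ra$. Since $W=2\varphi-m\|\cdot\|^2$ on $\cK$, this gives
\begin{equation}\label{eq:chain}
\cW'=-2\la g,\p_\tau\tu\ra .
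\end{equation}
Here $g=\p_\tau\tu$, so the first identity follows. The other two are \eqref{eq:weak} with $\phi=\tu$ and $\phi=q$.

Existence in (ii) is the existence theorem for Lipschitz perturbations of subgradient flows with initial value in the domain of $\varphi$ \cite[Th\'eor\`eme 3.6, Proposition 3.12]{Br73}. The estimate follows from the monotonicity of $\p\varphi$.
\end{proof}

\section{The sharp parabolic epiperimetric inequality}\label{sec:epi}

\subsection{The inequality at a fixed time}
The main estimate does not involve the evolution.

\begin{prop}\label{prop:loj}
There is $\delta_0=\delta_0(n,m)\in(0,\frac12)$ such that every admissible pair with $\|w\|\le1$ and $\delta\le\delta_0$ satisfies
\[
W(w)\le\|v\|_1^2\le\frac{C\delta}{|\ln\delta|^2},
\]
where the right-hand side is $0$ if $\delta=0$.
\end{prop}
\begin{proof}
Lemma \ref{lem:basic} gives $\|v\|_1^2\le C\delta$, so we may assume $\delta>0$. Define $R$ by $R^2=\frac1{34}|\ln\delta|$. It is large when $\delta_0$ is small.

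\emph{(i) The exterior region.} We claim that
\begin{equation}\label{eq:ext}
\int_{\{|y|\ge2R\}}(|\nabla v|^2+v^2)\,d\mu\le C\big(R^{-1}\|v\|_1^2+\delta^2+R^{-4}\delta\big).
\end{equation}
For $L>2R$ choose $\chi\in C_c^\infty(\{|y|>R\})$ with $0\le\chi\le1$, $|\nabla\chi|\le2$, and $\chi=1$ on $\{2R\le|y|\le L\}$. Put
\[
\psi:=\chi|y|^{-2},\qquad X:=\psi y,\qquad\phi:=X\cdot\nabla v-2m\psi v .
\]
Then $\psi+|\nabla\psi|+|X|+|DX|\le C/R$. Also $\phi\in W^{1,2}_\mu$, because $v\in W^{2,2}_{loc}$. The field $X$ is tangent to $\thin$, so integrating by parts produces no boundary term:
\begin{align*}
\la\nabla v,\nabla(X\cdot\nabla v)\ra&=\int\Big(\nabla v\cdot DX\,\nabla v+\tfrac12X\cdot\nabla|\nabla v|^2\Big)d\mu\\
&=\int\Big(\nabla v\cdot DX\,\nabla v+\big(X\cdot y-\tfrac12\di X\big)|\nabla v|^2\Big)d\mu .
\end{align*}
Since $X\cdot y=\chi$, we obtain
\begin{equation}\label{eq:bulk}
W(v,\phi)+\la g,\phi\ra\ge\frac14\int\chi|\nabla v|^2d\mu-CR^{-1}\big(\|v\|_1^2+\delta^2\big).
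\end{equation}
By \eqref{eq:contact} and $\cL P=0$, we have $\nu$-a.e.
\[
\phi=-\psi\,(y\cdot\nabla P-2mP)=-\tfrac12\psi\,\Delta P .
\]
The polynomial $\Delta P$ has degree at most $2m-2$, and $\|P\|\le1$. Hence $|\phi|\le C\chi|y|^{2m-4}\le CR^{-4}h$ holds $\nu$-a.e., and Lemma \ref{lem:basic} gives $\int\phi\,d\nu\le CR^{-4}\delta$. Combine this with \eqref{eq:weak} and \eqref{eq:bulk}, and let $L\to\infty$. This bounds the gradient term in \eqref{eq:ext}. The term $v^2$ is bounded by \eqref{eq:hardy}.

\emph{(ii) The interior region.} Let $d:=\max_{\overline{B'_{3R}}}P_-$, where $P_-=\max\{-P,0\}$. Choose $\eta\in C_c^\infty(B_{3R})$ with $0\le\eta\le1$, $|\nabla\eta|\le2$ and $\eta=1$ on $B_{2R}$. We have $\eta v=-\eta P\le d$ $\nu$-a.e., and the total mass of $\nu$ is at most $C\delta$. So \eqref{eq:weak} gives
\[
W(v,\eta v)\le Cd\delta+\delta\|v\| .
\]
Moreover, $W(v,(1-\eta)v)$ is at most $C$ times the left-hand side of \eqref{eq:ext}. Adding these bounds and using Lemma \ref{lem:basic}, we find
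\[
\|v\|_1^2\le C\big(R^{-1}\|v\|_1^2+\delta\|v\|_1+\delta^2+d\delta+R^{-4}\delta\big).
\]
For large $R$ this yields
\begin{equation}\label{eq:almost}
\|v\|_1^2\le C\delta\,(\delta+d+R^{-4}).
\end{equation}

\emph{(iii) The size of $d$.} Suppose $d>0$, and let $P(y_0)=-d$ with $y_0\in\overline{B'_{3R}}$. On $B_{4R}$ we have $|P|+|\nabla P|\le\Lambda:=CR^{2m}$. Hence $v\ge-P\ge d/2$ on $B'_{d/(2\Lambda)}(y_0)\subset B'_1(y_0)$. The trace inequality on $B_1^+(y_0)\subset B_{4R}$ gives
\[
c\,d^{\,n+1}\Lambda^{1-n}\le\int_{B'_1(y_0)}v^2dy'\le Ce^{16R^2}\|v\|_1^2\le Ce^{16R^2}\delta .
\]
Therefore $d^{\,n+1}\le Ce^{17R^2}\delta=C\delta^{1/2}$. Inserting this in \eqref{eq:almost} completes the proof.
\end{proof}

\subsection{Decay of the Weiss energy}
For $s>0$ let $\ell(s):=\ln(e^8+1/s)$. We use the conventions $1/\ell(0)=0$ and $0\cdot\ell(0)^4=0$.

\begin{lemma}\label{lem:ode}
Let $C_0\ge2$, let $E:[\tau_0,T)\to[0,C_0]$ be locally absolutely continuous, and let $J\ge0$ be measurable. Suppose that, almost everywhere, $E'\le-J^2$, and $E\le C_0J|\ln J|^{-2}$ whenever $J\le1/C_0$. Then, with constants depending only on $C_0$,
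\[
E'\le-cE^2\ell(E)^4,\qquad\int_\tau^TJ\le\frac C{\ell(E(\tau))},\qquad E(\tau)\,\ell(E(\tau))^4\le\frac C{1+\tau-\tau_0}.
\]
\end{lemma}
\begin{proof}
After a zero of $E$, both $E$ and $J$ vanish. So we may assume $E>0$.

We first show that $J\ge cE\ell(E)^2$. If $J\ge\min\{1/C_0,E^{1/2}\}$, this holds because $E\le C_0$. Otherwise $|\ln J|\ge c\,\ell(E)$, and it follows from the hypothesis. Consequently
\[
-E'\ge cJE\ell(E)^2\ge cE^2\ell(E)^4 .
\]
On $(0,C_0]$ we have $c/s\le-\ell'(s)\le1/s$ and $\ell\ge8$. Hence $(1/\ell(E))'\le-cJ$ and $\big(1/(E\ell(E)^4)\big)'\ge c$. Integrate these two inequalities, using that $E\ell(E)^4\le C$ at $\tau_0$.
\end{proof}

\begin{cor}\label{cor:decay}
Let $\tu$ be a trajectory.
\begin{itemize}
\item[(i)] If $\cW(\tau_0)<0$, then $m\|\tu(\tau)\|^2\ge|\cW(\tau_0)|e^{c(\tau-\tau_0)}$ for $\tau\ge\tau_0$.
\item[(ii)] Suppose that $\|\tu(0)\|\le1$, $\cW(0)\le1$, and $\cW\ge0$ on $[0,T)$, where $T\le\infty$. Then on $[0,T)$
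\begin{equation}\label{eq:epi}
\cW'\le-c\,\cW^2\ell(\cW)^4,\qquad\int_\tau^T\|\p_\tau\tu\|\le\theta(\cW(\tau)).
\end{equation}
Here $\theta(s):=C/\ell(s)$ for $s>0$, and $\theta(s):=0$ for $s\le0$.
\item[(iii)] If $\|\tu(0)\|\le1$ and $\cW\ge0$ on $[0,\infty)$, then $\tu(\tau)$ converges in $W^{1,2}_\mu$ to some $p\in\E^+_{2m}$, and \eqref{eq:rates} holds.
\end{itemize}
\end{cor}
\begin{proof}
(i) Lemma \ref{lem:basic} gives $\cW'=-2\delta^2\le c\,\cW$. Integrate, and use $\cW\ge-m\|\tu\|^2$.

(ii) By \eqref{eq:ident}, $\|\tu\|\le1$ on $[0,T)$. By Proposition \ref{prop:loj}, Lemma \ref{lem:ode} applies with $E=\cW$ and $J=\delta$.

(iii) We have $\cW(1)\le\int_0^1\cW\le\frac12$, so Lemma \ref{lem:ode} applies on $[1,\infty)$. It gives $\cW\,\ell(\cW)^4\le C/\tau$. In particular $\cW\le C/\tau$, so $\ell(\cW)\ge c\ln\tau$ for $\tau\ge2$. This proves the bound for $\cW$. It also shows that $\tu$ has a limit $p$ in $L^2_\mu$ and that $\cD(\tau)\le\int_\tau^\infty\delta\le C/\ln\tau$. The bound for $\cN(\tau)=2\int_\tau^\infty\cW$ follows by integration.

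Along a sequence $\tau_j\to\infty$ we have $\delta\to0$, and hence $v\to0$ by Lemma \ref{lem:basic}. Thus $p\in\E_{2m}$. Finally, $\frac14\|\nabla(\tu-p)\|^2=\cW+m\cD^2\to0$, and so $p\in\cK$.
\end{proof}

\section{Consequences of the epiperimetric inequality}\label{sec:cons}

\subsection{The uniform rate}
\begin{proof}[Proof of Theorem \ref{thm:upper}]
We have $H_u(r)=r^{-2}\int_{-r^2}^0|t|^{2m}\|\tu(-\ln|t|)\|^2dt$. If $\cW$ were negative at some time, Corollary \ref{cor:decay}(i) would give $H_u(r)\ge c_ur^{4m-2c}$ for small $r$. This is excluded if $\gamma<2c$. Hence $\cW\ge0$, and Corollary \ref{cor:decay}(iii) gives $p$ and \eqref{eq:rates}.

Suppose $p=0$. Apply Corollary \ref{cor:decay}(iii) to the normalized time shifts of $\tu$. This gives $T=T(n,m)$ such that $\|\tu(\tau+T)\|\le\frac12\|\tu(\tau)\|$ for all $\tau$. So $H_u(r)=O(r^{4m+\gamma})$ if $\gamma$ is small.
\end{proof}

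\begin{rmk}
Under the closeness assumption of \cite[Theorem 1.2]{Shi}, one can normalize so that $\|\tu(0)\|=1$ and $\cW(0)$ is small. Then $\|\tu(0)-p\|\le\theta(\cW(0))<1$, and so $p\ne0$.
\end{rmk}

\subsection{Fast and slow solutions}
Let $\tu$ be a trajectory that converges to $p\in\E^+_{2m}$. By Corollary \ref{cor:decay}(i), $\cW\ge0$. Define
\[
\rho(\tau):=\la p-\tu(\tau),h\ra=\int_\tau^\infty\!\!\int h\,d\nu .
\]
This function is nonnegative, nonincreasing, and tends to $0$. By \eqref{eq:ident} and \eqref{eq:dom}, $|\la p-P,q\ra|\le C\|q\|\rho$ for all $q\in\E_{2m}$. Therefore
\begin{equation}\label{eq:rho}
\rho\le\|P-p\|\le\min\{C\rho,\ \cD\}.
\end{equation}
For $s\ge0$ we introduce the nondecreasing function
\[
\omega_p(s):=\inf\big\{\|\phi\|_1^2:\ p-sh+\phi\in\cK\big\}.
\]
It measures the cost of restoring the constraint after $p$ has been lowered by $sh$. If $p\ne0$, then $\omega_p(s)=o(s^2)$ as $s\to0$, by Lemma \ref{lem:cut}.

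\begin{lemma}\label{lem:Z}
There is $K=K(n,m)\ge1$ such that $Z:=\rho^2-K\cW$ satisfies
\begin{equation}\label{eq:Z}
Z'\ge K^{-1}\cW-K\omega_p(K\rho)\qquad\text{for a.e. }\tau .
\end{equation}
\end{lemma}
\begin{proof}
Fix $\tau$, and let $\phi$ satisfy $p-K\rho h+\phi\in\cK$. If $K$ is large, \eqref{eq:rho} and \eqref{eq:dom} give $\rho h\le P+\phi$ on $\thin$. We integrate this against $\nu$. By \eqref{eq:contact}, \eqref{eq:weak}, Lemma \ref{lem:basic} and Young's inequality,
\begin{align*}
-\rho\rho'=\rho\int h\,d\nu\le\int(\phi-v)\,d\nu&=-W(v)+W(v,\phi)+\la g,\phi-v\ra\\
&\le-c\|v\|_1^2+C\|\phi\|_1^2+C\delta^2 .
\end{align*}
The constants here do not depend on $K$. Take the infimum over $\phi$, and use $\|v\|_1^2\ge\cW$ and $2\delta^2=-\cW'$. This gives \eqref{eq:Z} for large $K$.
\end{proof}

From now on $K$ is the constant of Lemma \ref{lem:Z}.

\begin{prop}\label{prop:dich}
Suppose that $p\ne0$ and that
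\begin{equation}\label{eq:S}
\omega_p(s)\le\frac{s^2}{2K^5}\qquad\text{for }0\le s\le K\rho(\tau_0).
\end{equation}
\begin{itemize}
\item[(i)] If $Z\le0$ on $[\tau_0,\infty)$, then the solution is fast.
\item[(ii)] If $Z(\tau_0)>0$, then the solution is slow, $p\in\p\E_{2m}^+$, and on $[\tau_0,\infty)$
\begin{equation}\label{eq:Zode}
0<Z\le\cD^2,\qquad Z'\ge-K\omega_p\big(2K\sqrt Z\big).
\end{equation}
\end{itemize}
\end{prop}
\begin{proof}
By \eqref{eq:Z} and \eqref{eq:S}, we have on $[\tau_0,\infty)$
\begin{equation}\label{eq:Z2}
Z'\ge\frac{\cW}K-\frac{\rho^2}{2K^2}=\frac1{K^2}\Big(\frac{\rho^2}2-Z\Big).
\end{equation}

(i) Here $\rho^2\le K\cW$. Since $\rho$ is nonincreasing, $-K\cW'\ge Z'\ge\cW/(2K)$. Thus $\cW=O(e^{-\tau/(2K^2)})$. By \eqref{eq:ident}, $\|\tu(\tau+1)-\tu(\tau)\|^2\le\cW(\tau)$. Summing gives $\cD=O(e^{-\tau/(4K^2)})$.

(ii) By \eqref{eq:Z2}, $Z'\ge-Z/K^2$, so $Z$ stays positive. By \eqref{eq:rho}, $Z\le\rho^2\le\cD^2$. Where $\rho^2\ge2Z$, \eqref{eq:Z2} gives $Z'\ge0$. Where $\rho^2<2Z$, \eqref{eq:Z} gives $Z'\ge-K\omega_p(2K\sqrt Z)$. This proves \eqref{eq:Zode}.

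Since $Z\to0$ and $\omega_p(s)=o(s^2)$, we get $(\ln Z)'\ge-o(1)$. So the solution is slow. If $p$ were an interior point of $\E_{2m}^+$, then $\omega_p$ would vanish near $0$. The positive function $Z$ would then be eventually nondecreasing, which contradicts $Z\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}(i) and of the necessity in (ii)]
Condition \eqref{eq:S} holds for all large $\tau_0$. Hence one of the two cases of Proposition \ref{prop:dich} occurs for some $\tau_0$. In particular, every slow solution has $p\in\p\E^+_{2m}$ and satisfies \eqref{eq:Zode} for large $\tau$.
\end{proof}

\section{Optimality}\label{sec:opt}

\subsection{Slow solutions with a prescribed blow-up}
We start the flow slightly outside the cone $\E^+_{2m}$, with very small energy. The initial value is adjusted so that the unstable modes do not grow and the limit is the given polynomial.

\begin{proof}[Proof of the sufficiency in Theorem \ref{thm:slow}(ii)]
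Let $p\in\p\E^+_{2m}\setminus\{0\}$. We may assume $\|p\|=\frac12$.

\emph{(i) The initial values.} Let $V$ be the orthogonal complement of $h$ in $\E_{2m}$, and let $\Pi_V$ be the orthogonal projection of $L^2_\mu$ to $V$. For $z\in V$ put
\[
q(z):=z+\Big(\sup_{\thin}\frac{-z}h\Big)h .
\]
The map $q$ is continuous by \eqref{eq:dom}. The point $q(z)$ is the only point of $\p\E^+_{2m}$ whose projection to $V$ is $z$. In particular $p=q(z_0)$, where $z_0:=\Pi_Vp$.

Let $\eps=\eps(n,m)>0$ be small. Take $\eta$ and $r\le\frac14$ from Lemma \ref{lem:cut}. Choose $r'>0$ such that $\|q(z)-p\|\le r/2$ whenever $\|z-z_0\|\le r'$. Then choose $\lambda>0$ so small that
\begin{equation}\label{eq:lambda}
2\lambda+\theta(\lambda^2)<\min\{r',\ r/(2K)\}.
\end{equation}
Let $\mathcal B:=\{(b,z)\in\E_<\times V:\ \|b\|\le\lambda,\ \|z-z_0\|\le r'\}$. For $a=(b,z)\in\mathcal B$, let $\tu_a$ be the trajectory with
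\[
\tu_a(0)=q(z)+\eta\,(b-\lambda h)=q(z)-\lambda h+b+e_a,\qquad e_a:=(\eta-1)(b-\lambda h).
\]
By Lemma \ref{lem:cut}, $\tu_a(0)\in\cK$, $\|\tu_a(0)\|\le1$ and $\|e_a\|_1\le2\eps\lambda$. Write $\cW_a$ for the energy of $\tu_a$. By \eqref{eq:spec},
\begin{equation}\label{eq:W0}
\cW_a(0)=W(b+e_a)\le-\tfrac12\|b\|^2+C\eps\lambda^2 .
\end{equation}
For small $\eps$ this gives $\cW_a(0)\le\lambda^2$, and $\cW_a(0)<0$ when $\|b\|=\lambda$.

\emph{(ii) The exit map.} Define
\[
T(a):=\inf\{\tau\ge0:\cW_a(\tau)\le0\}\in[0,\infty],\qquad\Phi(a):=\tu_a(T(a)).
\]
If $T(a)=\infty$, then $\Phi(a)$ is the limit given by Corollary \ref{cor:decay}(iii). By \eqref{eq:epi},
\begin{equation}\label{eq:Phi}
\|\Phi(a)-\tu_a(\tau)\|\le\theta(\cW_a(\tau))\qquad\text{if }\tau=0\text{ or }0<\tau<T(a).
\end{equation}

We claim that $\Phi:\mathcal B\to L^2_\mu$ is continuous. Let $a_j\to a$. By Lemma \ref{lem:flow}(ii), $\tu_{a_j}(\tau)\to\tu_a(\tau)$ for each $\tau$. By \eqref{eq:ident}, the functions $\tau\mapsto\|\tu_{a_j}(\tau)\|^2$ and their pointwise limit are convex and $C^1$. Hence their derivatives converge, that is, $\cW_{a_j}(\tau)\to\cW_a(\tau)$ for $\tau>0$. For $\tau=0$ the same follows from the formula for the initial values.

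If $T(a)=0$, then $\theta(\cW_{a_j}(0))\to0$, and \eqref{eq:Phi} with $\tau=0$ gives $\Phi(a_j)\to\Phi(a)$. If $T(a)>0$, fix $0<\tau<T(a)$. For large $j$ we have $\cW_{a_j}(\tau)>0$, so $\tau<T(a_j)$. Then \eqref{eq:Phi} gives
\[
\limsup_{j\to\infty}\|\Phi(a_j)-\Phi(a)\|\le2\theta(\cW_a(\tau)).
\]
The right-hand side tends to $0$ as $\tau\uparrow T(a)$. This proves the claim.

\emph{(iii) The choice of $a$.} Consider the continuous map
\[
\Psi:\mathcal B\to\E_<\times V,\qquad\Psi(a):=\big(\Pi_<\Phi(a),\ \Pi_V\Phi(a)-z_0\big).
\]
If $\|b\|=\lambda$, then $T(a)=0$, so $\|\Pi_<\Phi(a)-b\|\le2\eps\lambda<\|b\|$. For every $a$, \eqref{eq:Phi} gives
\begin{equation}\label{eq:near}
\|\Phi(a)-q(z)\|\le2\lambda+\theta(\lambda^2).
\end{equation}
So if $\|z-z_0\|=r'$, then $\|\Pi_V\Phi(a)-z\|<\|z-z_0\|$ by \eqref{eq:lambda}. Thus the linear homotopy from $\Psi$ to $(b,z)\mapsto(b,z-z_0)$ has no zero on $\p\mathcal B$. By the homotopy invariance of the Brouwer degree, $\Psi(a)=0$ for some $a=(b,z)\in\mathcal B$.

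Fix this $a$ and put $p_*:=\Phi(a)$. If $T(a)=\infty$, then $p_*\in\E^+_{2m}$. If $T(a)<\infty$, then $p_*\in\cK$, $\Pi_<p_*=0$ and $W(p_*)\le0$. By \eqref{eq:spec} we again get $p_*\in\E^+_{2m}$, and by uniqueness $\tu_a$ is constant after time $T(a)$. In both cases $\tu_a$ converges to $p_*\in\E_{2m}^+$, and $\Pi_Vp_*=z_0$.

\emph{(iv) The solution is slow and $p_*=p$.} We apply Proposition \ref{prop:dich} to $\tu_a$ and $p_*$, with $\tau_0=0$. By \eqref{eq:lambda}, \eqref{eq:Phi} and \eqref{eq:near}, we have $\|p_*-p\|\le r$ and $K\rho(0)\le K\theta(\lambda^2)\le r$. In particular $p_*\ne0$. Lemma \ref{lem:cut} gives \eqref{eq:S}, provided $\eps^2\le1/(2K^5)$.

By \eqref{eq:dom} and \eqref{eq:rho}, on $\thin$ we have
\[
q(z)-\lambda h+C\eps\lambda h\ \ge\ \Pi_{2m}\tu_a(0)\ \ge\ p_*-C\rho(0)h\ \ge\ -C\rho(0)h .
\]
Since $\inf_{\thin}q(z)/h=0$, it follows that $\rho(0)\ge c\lambda$ for small $\eps$. Together with \eqref{eq:W0}, this gives
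\[
Z(0)\ge(c^2-CK\eps)\lambda^2>0
\]
for small $\eps$. All the smallness conditions on $\eps$ involve only $n$ and $m$. By Proposition \ref{prop:dich}(ii), the solution is slow and $p_*\in\p\E^+_{2m}$. Hence $p_*=q(z_0)=p$.
\end{proof}

\begin{rmk}
These solutions have polynomial growth and are regular up to $t=0$. Indeed, let $q=q(z)$ and $M=\sup|\tu_a(0)-q|<\infty$. Test \eqref{eq:weak} with $\phi_\pm=(\pm(\tu_a-q)-Me^{m\tau})_+$. Since $\phi_+=0$ $\nu$-a.e.\ and $\nu\ge0$, we get $(\|\phi_\pm\|^2)'\le-2W(\phi_\pm)\le2m\|\phi_\pm\|^2$. Hence $\phi_\pm\equiv0$, which means $|u-q|\le M$ in the original variables. The interior estimates of \cite{AU,DGPT} for bounded solutions therefore apply. Since $p\ne0$, the origin is a singular free boundary point of frequency $2m$.
\end{rmk}

\subsection{Exact rates}
In this subsection constants may depend on the solution, $s$ is small, and $\tau$ is large.

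\begin{proof}[Proof of Theorem \ref{thm:exact}(i)]
The hypothesis says that $p(y',0)\ge c(1+|y'|^2)^{m-1}$. Hence $p\ge sh$ on $B'_{2R}$, where $R=c's^{-1/2}$. Let $\eta$ be a standard cut-off function equal to $1$ on $B_R$ and supported in $B_{2R}$. The competitor $\phi=s(1-\eta)h$ shows that $\omega_p(s)\le e^{-c/s}$. By \eqref{eq:Zode}, there is $\beta>0$ with $Z'\ge-Ke^{-2\beta/\sqrt Z}$. Thus
\[
\big(e^{\beta/\sqrt Z}\big)'\le CZ^{-3/2}e^{-\beta/\sqrt Z}\le C,
\]
and so $\cD\ge\sqrt Z\ge c/\ln\tau$.

By Theorem \ref{thm:upper}, we also have $\cD\le C/\ln\tau$. Hence there is a constant $B\ge2$ such that $\cD(2T)-\cD(T^B)\ge c/\ln T$ for all large $T$. By \eqref{eq:ident},
\[
\cN(T)=2\int_T^\infty\cW\,d\tau=4\int_T^\infty(\tau-T)\delta^2\,d\tau\ge2\int_{2T}^\infty\tau\delta^2\,d\tau .
\]
The Cauchy--Schwarz inequality now gives
\[
\frac{c^2}{(\ln T)^2}\le\Big(\int_{2T}^{T^B}\delta\,d\tau\Big)^2\le\int_{2T}^{T^B}\frac{d\tau}\tau\int_{2T}^\infty\tau\delta^2\,d\tau\le B\,\cN(T)\ln T .
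\]
This is the lower bound for $\cN$. Finally, $\cW=o(\tau^{-1}(\ln\tau)^{-4})$ would imply $\cN=o((\ln\tau)^{-3})$, which we have just excluded.
\end{proof}

It follows that the exponent $4$ in \eqref{eq:epi} cannot be increased, and hence neither can the exponent $2$ in Proposition \ref{prop:loj}.

For the remaining cases put
\begin{equation}\label{eq:kappa}
\kappa_1(s):=1/|\ln s|,\qquad\kappa_k(s):=s^{(k-1)/2}\quad(k\ge2).
\end{equation}
Let $Y>0$ be locally absolutely continuous with $Y(\tau)\to0$. Differentiating $Y^{-(k-1)/4}$ if $k\ge2$, and $(\ln Y)^2$ if $k=1$, shows that for large $\tau$
\begin{equation}\label{eq:Y}
\begin{split}
Y'\ge-CY\kappa_k(\sqrt Y)\quad&\text{implies}\quad\sqrt Y\ge\vartheta_k(C'\tau),\\
Y'\le-cY\kappa_k(\sqrt Y)\quad&\text{implies}\quad\sqrt Y\le\vartheta_k(c'\tau).
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:exact}(ii) and (iii)]
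In case (ii) set $k=n-1$. In case (iii) choose orthogonal coordinates $y'=(\xi,z)\in\R^k\times\R^{n-1-k}$ in which $p(y',0)$ is a positive definite quadratic form in $\xi$.

\emph{Step 1: lower bounds.} By \eqref{eq:Zode} and \eqref{eq:Y}, it suffices to prove $\omega_p(s)\le Cs^2\kappa_k(s)$. We use the functions $\chi_s$ of Lemma \ref{lem:cap}.

In case (ii), the top degree part of $p(y',0)$ is positive away from $0$. So there is $R_0$ with
\begin{equation}\label{eq:coerc}
p\ge ch\quad\text{on }\thin\setminus B'_{R_0}.
\end{equation}
If the zeros $y_i$ of $p(\cdot,0)$ are nondegenerate, there are finitely many of them, and $\{p<sh\}\cap\thin$ is covered by the balls $B'_{\sqrt{Cs}}(y_i)$. The competitor $\phi=Cs\sum_i\chi_{Cs}(y-y_i)$ gives the required bound.

In case (iii) put $\zeta:=(1+|z|^2)^{1/2}$. On $\thin$ we have $sh-p\le C_1s\zeta^2-c_1|\xi|^2$. Hence
\[
\phi:=C_1s\,\zeta^2\chi\big((\xi,y_n)/\zeta\big),\qquad\chi:=\chi_{C_1s/c_1},
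\]
is a competitor. It satisfies $|\phi|+|\nabla\phi|\le Cs\zeta^2(\chi+|\nabla\chi|)((\xi,y_n)/\zeta)$. Integrating first in $(\xi,y_n)$, we get
\[
\|\phi\|_1^2\le Cs^2\kappa_k(s)\int\zeta^{k+5}e^{-|z|^2}dz\le Cs^2\kappa_k(s).
\]

\emph{Step 2: reduction of the upper bounds.} For $q\in\E^+_{2m}$, \eqref{eq:ident} gives the Monneau type monotonicity (cf.\ \cite{DGPT})
\begin{equation}\label{eq:monneau}
(\|\tu-q\|^2)'=-2\cW-2\int q\,d\nu\le-2\cW\le0 .
\end{equation}
Let $E:=\cD^2+\cW$. By \eqref{eq:monneau} and Lemma \ref{lem:basic}, $E'\le-2\cW-2\delta^2\le-c\|v\|_1^2$. If $E$ vanishes at some time there is nothing to prove. Otherwise, by \eqref{eq:Y}, it suffices to show
\begin{equation}\label{eq:goal}
\|v\|_1^2\ge cE\kappa_k(\sqrt E).
\end{equation}

Fix $\tau$ and let $d:=\sup_{\thin}P_-/h$. This is small, since $d\le C\|P-p\|$. The polynomial $q:=P+dh$ lies in $\E^+_{2m}$, so \eqref{eq:monneau} gives $\|p-q\|\le\|\tu(\tau)-q\|$. Therefore
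\[
\cD\le2\|\tu(\tau)-q\|\le2(\|v\|+d).
\]
If $d\le\|v\|_1$, then $E\le17\|v\|_1^2$ and \eqref{eq:goal} holds. So assume $d>\|v\|_1$. Then $\|P-p\|\le4d$ and $E\le17d^2$. It remains to prove
\begin{equation}\label{eq:goal2}
\|v\|_1^2\ge cd^2\kappa_k(d).
\end{equation}

\emph{Step 3: proof of \eqref{eq:goal2}.} Recall that $v\ge-P$ on $\thin$.

In case (ii), $P>0$ on $\thin\setminus B'_{R_0}$ by \eqref{eq:coerc}. So $P(\cdot,0)$ attains its minimum at some $y_0\in B'_{R_0}$, and $P(y_0)\le-cd$. The tangential gradient of $P$ vanishes at $y_0$. Hence $v\ge cd/2$ on $B'_{c'\sqrt d}(y_0)$, and Lemma \ref{lem:cap}(ii) gives \eqref{eq:goal2}.

In case (iii), write $P(y',0)=\alpha+y'\cdot By'$ with $B$ symmetric. Then $|\alpha|\le Cd$ and $c_hd=\max\{-\alpha,-\lambda_{\min}(B)\}$. Let $y_0=0$ if the maximum equals $-\alpha$. Otherwise let $y_0$ be a large fixed multiple of a unit eigenvector for $\lambda_{\min}(B)$. In both cases $y_0=(\xi_0,z_0)$ satisfies $|y_0|\le C$ and $P(y_0)\le-cd$. Since $p(y_0)\le P(y_0)+Cd\le Cd$, we have $|\xi_0|\le C\sqrt d$.

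For $\sigma\in(0,1)$, both $p$ and $P-p$ oscillate by at most $C\sigma d$ on the set
\[
\{|\xi-\xi_0|\le\sigma\sqrt d,\ |z-z_0|\le\sigma,\ y_n=0\}.
\]
For a small fixed $\sigma$ we therefore have $v\ge cd/2$ on this set. Apply Lemma \ref{lem:cap}(ii) in the variables $(\xi,y_n)$ for a.e.\ $z$ with $|z-z_0|\le\sigma$, and integrate in $z$. This gives \eqref{eq:goal2}.
\end{proof}

\section{Perturbation}\label{sec:pert}
We now allow an inhomogeneity, under the decay assumption used in \cite[Section 5]{Shi}. For some $M\ge0$ and $\eps_0\in(0,1)$, suppose that
\begin{equation}\label{eq:f}
\Big(\int_{\R^n_+}f^2G\,dx\Big)^{1/2}\le M|t|^{m-1+\eps_0}\qquad\text{for }t\in(-1,0).
\end{equation}

\begin{thm}\label{thm:pert}
There are $\gamma,C>0$, depending only on $n$, $m$ and $\eps_0$, with the following property. Let $u$ solve \eqref{eq:P}, and suppose that \eqref{eq:f} holds and $H_u(r)=O(r^{4m-\gamma})$. Put $A:=\|\tu(0)\|+M$. Then $u$ has a blow-up $p\in\E^+_{2m}$ with $\|p\|\le CA$, and for $\tau\ge2$
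\[
\cD(\tau)\le\frac{CA}{\ln\tau},\qquad|\cN(\tau)|\le\frac{CA^2}{(\ln\tau)^3},\qquad|\cW(\tau)|\le\frac{CA^2}{\tau(\ln\tau)^4}.
\]
Either $p\ne0$ or $H_u(r)=O(r^{4m+\gamma})$.
\end{thm}
\begin{proof}
Constants may depend on $\eps_0$. In \eqref{eq:flow} we have $\|F\|\le\beta:=Me^{-\eps_0\tau}$. For a.e.\ $\tau$ the pair $(\tu,g)$ with $g=\p_\tau\tu-F$ is admissible. By \eqref{eq:chain} and \eqref{eq:weak},
\begin{equation}\label{eq:pertid}
\cW'\le-\|g\|^2+\beta^2,\qquad(\|\tu\|^2)'=-2\cW+2\la F,\tu\ra .
\end{equation}
Put $E:=\cW+\beta^2/\eps_0$ and $J:=(\|g\|^2+\beta^2)^{1/2}$. Then $E'\le-J^2$ and $\|\p_\tau\tu\|\le2J$.

By Lemma \ref{lem:basic}, $E\ge-CJ^2$. If $E$ were negative at some time, then $m\|\tu\|^2\ge-E$ would grow at least like $e^{c\tau}$. For small $\gamma$ this contradicts the bound on $H_u$. Hence $E\ge0$, and \eqref{eq:pertid} gives
\[
(\|\tu\|^2)'\le Ce^{-\eps_0\tau}(\|\tu\|^2+M^2).
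\]
So $\|\tu\|\le CA$. After dividing $u$ by $CA$, we may assume $\|\tu\|\le1$ and $M\le1$. Then \eqref{eq:pertid} gives $E(1)\le\int_0^1E\le C$.

By Proposition \ref{prop:loj}, $E\le CJ|\ln J|^{-2}$ whenever $J\le\delta_0$. So Lemma \ref{lem:ode} applies on $[1,\infty)$. As in Corollary \ref{cor:decay}(iii), we get
\[
E(\tau)\le\frac C{\tau(\ln\tau)^4},\qquad\int_\tau^\infty J\le\frac C{\ln\tau},
\]
and $\tu$ converges to some $p\in\E^+_{2m}$. This proves the bounds for $\cW$ and $\cD$. The bound for $\cN$ follows by integrating the second relation in \eqref{eq:pertid}.

If $p=0$, apply the bound for $\cD$ to the time shifts of $\tu$. It shows that $\|\tu\|+\beta$ is halved on every interval of a fixed length. Thus $H_u(r)=O(r^{4m+\gamma})$ for small $\gamma$.
\end{proof}

This quantifies the continuous dependence of the blow-ups proved in \cite{DGPT}.

\begin{cor}
Let $u$ solve the Signorini problem with $f=0$ in $B_4^+\times(-4,0]$, with $|u|+|\nabla u|\le1$ and $D^2u,\p_tu\in L^2$. Let $\Sigma$ be the set of points $z\in B_1'\times(-1,0]$ at which $u(z+(x,t))=O((|x|^2+|t|)^m)$ for $t\le0$. Then $u$ has a blow-up $p_z\in\E^+_{2m}$ at each $z\in\Sigma$, and
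\[
\|p_{z_1}-p_{z_2}\|\le\frac{C}{\ln\big|\ln|z_1-z_2|\big|}\qquad\text{for }z_1,z_2\in\Sigma,\quad 0<|z_1-z_2|\le c .
\]
\end{cor}
\begin{proof}
Let $\eta\in C_c^\infty(B_2)$ be radial and nonnegative, with $\eta=1$ on $B_1$. The function $\eta(x)u(z+(x,t))$ solves \eqref{eq:P} with a bounded $f$ that vanishes for $|x|\le1$. So Theorem \ref{thm:pert} applies with $\eps_0=\frac12$ and $A\le C$. For $t\in[-2,-\frac12]$ and small $r$ it gives
\[
\big\|r^{-2m}u(z+(r\,\cdot\,,r^2t))-p_z(\cdot,t)\big\|_{L^2(B_2^+)}\le\frac C{\ln|\ln r|}.
\]
Take $r=|z_1-z_2|^{1/4}$. Then $z_1=z_2+(r\xi,r^2s)$ with $\xi_n=0$ and $|\xi|+|s|\le2r^2$. Comparing the estimates at $z_1$ and $z_2$ yields
\[
\|p_{z_1}(\cdot,-1)-p_{z_2}(\cdot+\xi,s-1)\|_{L^2(B_1^+)}\le\frac C{\ln|\ln r|}.
\]
Removing the shift $(\xi,s)$ costs at most $Cr^2$. All norms on $\E_{2m}$ are equivalent, so the claim follows.
\end{proof}

\appendix
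\section{Two capacity estimates}
The functions $\kappa_k$ were defined in \eqref{eq:kappa}. In the first lemma, balls are taken in $\R^{k+1}$ and constants depend on $k$.

\begin{lemma}\label{lem:cap}
Let $k\ge1$ and $0<s\le\frac14$.
\begin{itemize}
\item[(i)] There is a Lipschitz function $\chi_s:\R^{k+1}\to[0,1]$, equal to $1$ on $B_{\sqrt s}$ and to $0$ outside $B_1$, with $\|\chi_s\|_{W^{1,2}}^2\le C\kappa_k(s)$.
\item[(ii)] If $w\in W^{1,2}(B_1^+)$ and $w\ge1$ on $B'_{\sqrt s}$, then $\|w\|^2_{W^{1,2}(B_1^+)}\ge c\,\kappa_k(s)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $I(r)=\int_r^1\varrho^{-k}d\varrho$ and $r_0=\sqrt s$. Then $I(r_0)$ is comparable to $1/\kappa_k(s)$. For (i), take $\chi_s(x)=\min\{1,I(|x|)/I(r_0)\}$ in $B_1$ and use the Poincar\'e inequality.

For (ii), let $\bar w(r)$ be the mean of $w$ over the half sphere of radius $r$, and let $N=\|w\|_{W^{1,2}(B_1^+)}$. The scaled trace and Poincar\'e inequalities on $B_{r_0}^+$ give $1\le\bar w(r_0)+Cr_0^{(1-k)/2}N$. Integration along rays gives $|\bar w(r_0)-\bar w(1)|\le CI(r_0)^{1/2}N$. Also $|\bar w(1)|\le CN$. Together these yield $1\le CI(r_0)N^2$.
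\end{proof}

\begin{lemma}\label{lem:cut}
Let $p\in\E_{2m}^+\setminus\{0\}$ and $\eps>0$. There are $r>0$ and a compactly supported Lipschitz function $\eta:\R^n\to[0,1]$ with the following property. For every polynomial $b$ of degree at most $2m$, and every $q\in\E^+_{2m}$ with $\|q-p\|\le r$,
\[
\|(1-\eta)b\|_1\le\eps\|b\|,\qquad\text{and}\qquad q+\eta b\in\cK\quad\text{if }\|b\|\le r .
\]
In particular, $\omega_q(s)\le\eps^2s^2$ for $0\le s\le r$.
\end{lemma}
\begin{proof}
Choose a cut-off function $\eta_1$, equal to $1$ on a large ball, such that $\|(1-\eta_1)b\|_1\le\frac\eps2\|b\|$ for all $b$. The polynomial $p(\cdot,0)$ is not identically zero. So the compact set $S:=\{p=0\}\cap\thin\cap\operatorname{supp}\eta_1$ has finite $\mathcal H^{n-2}$ measure, and therefore zero $W^{1,2}(\R^n)$ capacity. For $n\ge3$ see \cite[Section 4.7]{EG}; for $n=2$ the set is finite and Lemma \ref{lem:cap}(i) applies.

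Hence there are Lipschitz functions $\eta_2:\R^n\to[0,1]$, equal to $1$ near $S$, with arbitrarily small $W^{1,2}$ norm. For a suitable one, $\eta:=\eta_1(1-\eta_2)$ satisfies the first estimate.

By compactness, $p\ge\sigma h$ on $\operatorname{supp}\eta\cap\thin$ for some $\sigma>0$. On this set \eqref{eq:dom} gives $q+\eta b\ge(\sigma-Cr)h\ge0$ if $r$ is small. On the rest of $\thin$ we have $q+\eta b=q\ge0$. For the last assertion, take $b=-sh$ and $\phi=s(1-\eta)h$.
\end{proof}

\end{document}
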